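\documentclass[a4paper,11pt]{article}
\usepackage[UKenglish]{babel}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bF}{\mathbf{F}}
\DeclareMathOperator{\NRD}{NRD}
\DeclareMathOperator{\LIN}{LIN}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\ex}{ex}

\title{Non-Redundancy of Punctured Linear Equations\\ over Every Finite Abelian Group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An instance of a constraint satisfaction problem is \emph{non-redundant} if none of its constraints follows from the others. We consider the constraint ``$x_1+\dots+x_r=0$, and not all $x_i$ are zero'' over a finite abelian group of order at least $3$, and show that its largest non-redundant instances on $n$ variables have $n^{r/2+o(1)}$ constraints. For $r=3$ this determines an exponent left open by Brakensiek and Guruswami (STOC 2025). Over $\Z_3$ they placed it between $1.5$ and $1.6$, and over $\Z_6$ we know of no earlier bound below $2$. The proof rests on a structure theorem: in a group of bounded exponent, any $n^{r/2+\delta}$ solutions of the equation on $n$ elements include polynomially many that lie in one subgroup of polynomial size. As an application, we determine the exponent of the optimal sparsifiers for these constraints.
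\end{abstract}

\section{Introduction}

\emph{Redundancy} is what allows a large system of constraints to be replaced by a small one, and several areas of computer science have tried to measure it.

One such area is sparsification. Bencz\'ur and Karger~\cite{BK} approximated all cuts of a graph by a reweighted subgraph of near-linear size. Kogan and Krauthgamer~\cite{KK} asked for the analogue for constraint satisfaction problems (CSPs), and Khanna, Putterman and Sudan~\cite{KPS} obtained it for linear equations. Another area is kernelisation, where the aim is a small equivalent instance. Here Chen, Jansen and Pieterse~\cite{CJP} and Lagerkvist and Wahlstr\"om~\cite{LW} gave algebraic conditions under which linearly many constraints suffice.

Both lines of work lead to the following parameter, introduced by Bessiere, Carbonnel and Katsirelos~\cite{BCK}.

\begin{definition}
Let $P\subseteq D^r$ be a predicate on a finite domain $D$. An \emph{instance} consists of a set $X$ of variables and a set $C\subseteq X^r$ of clauses. An assignment $\sigma:X\to D$ \emph{satisfies} a clause $(x_1,\dots,x_r)$ if $(\sigma(x_1),\dots,\sigma(x_r))\in P$. The instance is \emph{non-redundant} if, for every clause, some assignment violates that clause and satisfies all the others. The largest number of clauses in a non-redundant instance with $n$ variables is denoted by $\NRD(P,n)$.
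\end{definition}

Brakensiek and Guruswami~\cite{BG} proved that this parameter gives the size of optimal sparsifiers for every CSP, up to polylogarithmic factors. It can be hard to determine, and its range of behaviour is wide: Brakensiek, Guruswami, Jansen, Lagerkvist and Wahlstr\"om~\cite{BGJLW} showed that every rational number $s\ge1$ occurs as its exponent.

A basic example shows the difficulty. A linear equation over a finite abelian group $G$ has non-redundancy $O(n)$, because each clause of a non-redundant instance strictly shrinks the group of solutions. Now delete a single tuple from the equation:
\[
 \LIN^*_{r,G}=\{(a_1,\dots,a_r)\in G^r\mid a_1+\dots+a_r=0\}\setminus\{(0,\dots,0)\}.
\]
Linear algebra now gives only the bound $O(n^{r-1})$. The ternary case was studied in~\cite{BG}, where the lower bound $\Omega(n^{3/2})$ is proved for $|G|\ge3$. The same paper gives a power saving over $n^2$ for cyclic groups of prime order. For $\Z_3$ the bound is $\widetilde O(n^{1.6})$, which made this the first predicate known to have a non-integral exponent. The value of the exponent was left open.

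Composite orders present a further obstacle. The upper bound of~\cite{BG} views a non-redundant instance as a \emph{matching vector family}, and uses the fact that modulo a prime such families have size polynomial in their dimension. Modulo $6$ this is false, by Grolmusz's construction~\cite{Gro}. We are not aware of any power saving over the quadratic bound for $\LIN^*_{3,\Z_6}$. Our main result determines the exponent for all groups and arities.

\begin{theorem}[Main]\label{thm:main}
For every $r\ge3$ and every finite abelian group $G$ with $|G|\ge3$,
\[
 \Omega(n^{r/2})\le \NRD(\LIN^*_{r,G},n)\le n^{r/2+o(1)}.
\]
\end{theorem}

The upper bound does not depend on which solutions are deleted, and it comes with an algorithm. Say that $P\subseteq D^r$ \emph{embeds in an equation} if there are a finite abelian group $G$ and injections $\theta_1,\dots,\theta_r:D\to G$ such that $\sum_i\theta_i(a_i)=0$ for all $(a_1,\dots,a_r)\in P$.

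\begin{theorem}\label{thm:alg}
Fix $r\ge3$, $\delta>0$ and a predicate $P\subseteq D^r$ that embeds in an equation. Given an instance with $n$ variables, one can find in time $n^{O(\log n)}$ a subset of $O(n^{r/2+\delta})$ clauses with the same satisfying assignments. In particular, $\NRD(P,n)\le n^{r/2+o(1)}$.
\end{theorem}

Most of the work goes into the following statement, which does not mention CSPs. We call a finite abelian group $M$ an \emph{$m$-torsion group} if $mM=0$, where $m\ge2$.

\begin{theorem}\label{thm:structure}
For all $m$, $r\ge3$ and $\delta>0$ there is $K$ such that the following holds for large $n$. Let $A_1,\dots,A_r$ be subsets of an $m$-torsion group $M$, each of size at most $n$. Let $\W\subseteq A_1\times\dots\times A_r$ be a set of at least $n^{r/2+\delta}$ tuples with sum zero. Then there is a subgroup $V\le M$ with
\[
 |V|\le n^K\qquad\text{and}\qquad |\W\cap V^r|\ge n^{\delta/(6r)}.
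\]
\end{theorem}

The threshold $r/2$ cannot be lowered (Remark~\ref{rem:sharp}). Theorem~\ref{thm:structure} produces polynomially many clauses in \emph{logarithmic} dimension. It is therefore enough to know that matching vector families have subexponential size, and this is true for every modulus.

Bedert, Nakajima, Okrasa and \v{Z}ivn\'y~\cite{BNOZ} used the Balog--Szemer\'edi--Gowers and Polynomial Freiman--Ruzsa theorems to locate a small subspace inside the linear relaxation of a 1-in-3-SAT instance, where a bound for small spaces then applies. That route needs nearly $n^2$ ternary clauses. To reach $n^{3/2+\delta}$ we build on work of Cohen and Zakharov~\cite{CZ} on sets with moderate doubling, and above all on that of Leng and Mili\'cevi\'c~\cite{LM}, who describe subsets of $\mathbb F_p^d$ whose additive energies are tightly controlled over a range of orders. We have no such control, and our groups need not be vector spaces, so we prove the versions that we need.

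\paragraph{Application}
An \emph{$\varepsilon$-sparsifier} of an instance is a weighted subset of its clauses in which, for every assignment, the weight of the violated clauses is within a factor $1\pm\varepsilon$ of the number of violated clauses in the instance.

\begin{theorem}[\cite{BG}]\label{thm:BG}
For a fixed predicate $P$ and any $\varepsilon\in(0,1)$, every instance with $n$ variables has an $\varepsilon$-sparsifier with at most $\NRD(P,n)(\log n)^{O(1)}/\varepsilon^2$ clauses.
\end{theorem}

\begin{corollary}
For $r\ge3$ and $|G|\ge3$, every instance of $\LIN^*_{r,G}$ has an $\varepsilon$-sparsifier with at most $n^{r/2+o(1)}/\varepsilon^2$ clauses, and some instances require $\Omega(n^{r/2})$ clauses.
\end{corollary}
\begin{proof}
Combine Theorems~\ref{thm:main} and~\ref{thm:BG}, and note that a sparsifier of a non-redundant instance must keep every clause.
\end{proof}

We do not know whether the factor $n^{o(1)}$ in Theorem~\ref{thm:main} can be removed, or whether the algorithm can be made to run in polynomial time.

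\paragraph{Paper structure}
Section~\ref{sec:add} proves Theorem~\ref{thm:structure}. Section~\ref{sec:mv} bounds matching vector families. Section~\ref{sec:alg} combines the two to prove Theorem~\ref{thm:alg}. Section~\ref{sec:lower} gives the lower bound that completes Theorem~\ref{thm:main}.

\section{Additive combinatorics}\label{sec:add}

Throughout, $M$ is an $m$-torsion group, $\pi_V:M\to M/V$ is the quotient map, $n\ge2$, and logarithms are in base $2$. Random variables take finitely many values. We write $H$ for entropy and $I$ for mutual information. The Ruzsa distance is $d[X;Y]=H(X'-Y')-\frac12H(X)-\frac12H(Y)$, where $X',Y'$ are independent copies of $X,Y$. We need two results of Gowers, Green, Manners and Tao.

\begin{theorem}[Polynomial Freiman--Ruzsa {\cite[Theorems 1.1 and 1.3]{GGMT2}}]\label{thm:pfr}\
\begin{enumerate}
\item[(i)] If $A\subseteq M$ is non-empty and $|A+A|\le K|A|$, then $A$ is covered by $(2K)^{O_m(1)}$ cosets of a subgroup of size at most $|A|$.
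\item[(ii)] For $M$-valued $X,Y$ there is a subgroup $U$ whose uniform distribution $\mathbf u_U$ satisfies $d[X;\mathbf u_U]\le O_m(d[X;Y])$.
\end{enumerate}
\end{theorem}

\begin{lemma}[Entropic Balog--Szemer\'edi--Gowers {\cite[Lemma A.2]{GGMT1}}]\label{lem:bsg}
For jointly distributed $M$-valued $X,Y$ and $Z=X+Y$,
\[
 \E_{z\sim Z}\,d[(X|Z=z);(Y|Z=z)]\le 3I(X;Y)+2H(Z)-H(X)-H(Y).
\]
\end{lemma}

We use them in the following form.

\begin{corollary}\label{cor:triple}
Suppose that $Y_1+Y_2+Y_3=0$ and that each $Y_i$ takes at most $n$ values. Let $\Delta=\sum_{i<j}I(Y_i;Y_j)$. Then there is a subgroup $U$, depending on the value of $Y_3$, with $|U|\le n^{O_m(1)}$ and $H(\pi_UY_2\mid Y_3)\le O_m(\Delta)$.
\end{corollary}
\begin{proof}
Any two of the $Y_i$ have the same joint entropy, so the right-hand side of Lemma~\ref{lem:bsg} for $Y_2,Y_1$ equals $\Delta$. Apply Theorem~\ref{thm:pfr}(ii) for each value of $Y_3$. For any $Y$ we have $d[Y;\mathbf u_U]=H(\pi_UY)+\frac12(\log|U|-H(Y))$ and $H(Y)\le H(\pi_UY)+\log|U|$. Hence both $H(\pi_UY)$ and $\log|U|-H(Y)$ are at most $2d[Y;\mathbf u_U]$. The bound on $|U|$ follows because each distance given by Lemma~\ref{lem:bsg} is at most $\log n$.
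\end{proof}

We treat independent summands first. The next proposition says that, modulo a subgroup of polynomial size, adding them loses almost no entropy. It is a bounded-torsion form of a result of Cohen and Zakharov~\cite{CZ}. Our proof follows their scheme of sums and fibres, together with the $m\times m$ array of~\cite{GGMT2}.

\begin{proposition}\label{prop:indep}
For all $N\ge1$ and $\varepsilon>0$ there is $K=K(m,N,\varepsilon)$ such that the following holds. If $X$ takes at most $n$ values in $M$, and $X_1,\dots,X_N$ are independent copies of $X$, then some subgroup $V$ with $|V|\le n^K$ satisfies
\[
 N\,H(\pi_VX)\le H(X_1+\dots+X_N)+\varepsilon\log n.
\]
\end{proposition}

A \emph{pair} $\bZ=(Z;T)$ is an $M$-valued variable $Z$ together with side information $T$. Take independent copies $(Z_i;T_i)$ and put $S_j=Z_1+\dots+Z_j$. The \emph{entropy} and the \emph{loss} of $\bZ$ are
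\[
 H(\bZ)=H(Z\mid T),\qquad \ell(\bZ)=mH(\bZ)-H(S_m\mid T_1,\dots,T_m).
\]
The pair has $m$ \emph{children}: the sum $(S_m;T_1,\dots,T_m)$, and the fibres $\bF_j=(Z_1;S_j,T_1,\dots,T_j)$ for $2\le j\le m$. Conditionally on the $T_i$, we have $H(\bF_j)=H(Z_1)+H(S_{j-1})-H(S_j)$, and this is non-decreasing in $j$ by data processing. Hence
\begin{equation}\label{eq:children}
 \sum_{j=2}^mH(\bF_j)=\ell(\bZ),\qquad
 \sum_{\bZ'\text{ child}}H(\bZ')=mH(\bZ),\qquad
 \ell(\bZ)\le mH(\bF_m)\le mH(\bZ).
\end{equation}

\begin{lemma}\label{lem:array}
Let $\Gamma=\sum_{\bZ'\text{ child}}\ell(\bZ')-m\ell(\bZ)$. Then $\Gamma\ge0$. Moreover, if $Z$ takes at most $n$ values, then there are variables $F,R,\Omega$ and a subgroup $U$ determined by $(R,\Omega)$ such that:
\begin{enumerate}
\item[(i)] $(F;R)$ is a copy of $\bF_m$, with some independent data appended to its side information;
\item[(ii)] $|U|\le n^{O_m(1)}$ and $I(F;\Omega\mid R)+H(\pi_UF\mid R,\Omega)\le O_m(\Gamma)$.
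\end{enumerate}
\end{lemma}
\begin{proof}
Take independent copies $(Z_{ij};T_{ij})$ of $\bZ$ for $0\le i,j<m$. Let $T$ be the list of all $T_{ij}$, let $W=\sum_{i,j}Z_{ij}$, and let $\mathcal R$ and $\mathcal C$ be the lists of row sums and column sums. The loss of the sum child is $H(\mathcal C\mid W,T)$.

Expand $H(\mathcal C\mid\mathcal R,T)$ by the chain rule, starting from the last column, and in each term condition also on all entries of the later columns. The term for column $j-1$ becomes the entropy of a sum of $m$ independent copies of $\bF_j$. By~\eqref{eq:children},
\[
 H(\mathcal C\mid\mathcal R,T)\ge\sum_{j=2}^m\bigl(mH(\bF_j)-\ell(\bF_j)\bigr)=m\ell(\bZ)-\sum_{j=2}^m\ell(\bF_j).
\]
Thus $0\le I(\mathcal R;\mathcal C\mid W,T)\le\Gamma$. The entries are identically distributed, so the same bound holds if the rows or the columns are replaced by the lines $i+j\equiv\text{const}\pmod m$. Put
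\[
 Y_1=\sum_{i,j}iZ_{ij},\qquad Y_2=\sum_{i,j}jZ_{ij},\qquad Y_3=-\sum_{i,j}(i+j)Z_{ij}.
\]
These sum to zero. As $mM=0$, each is a function of one of the three lists of line sums, so any two have mutual information at most $\Gamma$ given $(W,T)$. Applying Corollary~\ref{cor:triple} for each value of $(W,T)$ gives a subgroup $U(Y_3,W,T)$ of size $n^{O_m(1)}$ with $H(\pi_UY_2\mid Y_3,W,T)\le O_m(\Gamma)$.

Sample $\Omega$ from the law of $Y_3$ given $(Y_2,W,T)$, conditionally independently of everything else, and from now on let $U=U(\Omega,W,T)$. Then
\[
 H(\pi_UY_2\mid\Omega,W,T)\le O_m(\Gamma),\qquad I\bigl((Z_{ij})_{i,j};\Omega\mid W,T\bigr)\le\Gamma .
\]
Let $F=Z_{01}$. Let $R$ consist of $T$, the sum $F+Z_{10}+\dots+Z_{m-1,0}$, and all entries that do not occur in this sum. Then (i) holds. Since $R$ determines $W$, $T$ and $Y_2-F$, so does (ii).
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:indep}]
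Choose $L_0$ with $m^{L_0}\ge N$, and put
\[
 \varepsilon'=\varepsilon m^{-L_0},\qquad \rho_0=\varepsilon'm^{-L_0},\qquad \tau=c_m\rho_0^2,\qquad L=L_0+\lceil m^2/\tau\rceil+1,
\]
where $c_m\in(0,1)$ is sufficiently small. We may assume $\varepsilon\le1$. Consider the descendants of the pair $(X;\varnothing)$ to depth $L$. There are boundedly many, and each consists of fixed integer linear forms in at most $m^L$ copies of $X$. Choose $K_1=K_1(m,L)$ so that any sum of $m$ subgroups supplied by Lemma~\ref{lem:array} for such a pair has size at most $n^{K_1}$. Finally, let $\varepsilon_1>0$ be small in terms of all these parameters.

We first choose $V$. Let $\Psi(V)$ be the sum of the joint entropies $H(Z,T)$ over the descendants of $(\pi_VX;\varnothing)$ to depth $L$. Enlarging $V$ cannot increase any term, and $\Psi(0)=O(\log n)$. Starting from $V=0$, enlarge $V$ by a factor of at most $n^{K_1}$ whenever this lowers $\Psi$ by $\varepsilon_1\log n$. The process stops after boundedly many steps. Replace $M$ by $M/V$ and $X$ by $\pi_VX$. Now every descendant $(Z;T)$ to depth $L$ and every subgroup $U$ with $|U|\le n^{K_1}$ satisfy
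\begin{equation}\label{eq:stable}
 H(Z\mid\pi_UZ,T)\le H(Z,T)-H(\pi_UZ,\pi_UT)\le\varepsilon_1\log n.
\end{equation}

We claim that every descendant to depth $L_0$ has loss at most $\varepsilon'\log n$. This suffices. Applied to the repeated sum children, it shows that a sum of $m^{L_0}$ copies of $X$ has entropy at least $m^{L_0}H(X)-\varepsilon\log n$. By subadditivity, a sum of $N$ copies then has entropy at least $NH(X)-\varepsilon\log n$.

Suppose that some $\bZ$ violates the claim. Its ratio $\rho=\ell(\bZ)/H(\bZ)$ is at least $\rho_0$, and $H(\bZ)\ge(\varepsilon'/m)\log n$. While some child satisfies $\ell(\bZ')>\rho H(\bZ')+\tau H(\bZ)$, replace $\bZ$ by that child and update $\rho$. By~\eqref{eq:children}, each move raises $\rho$ by at least $\tau/m$ and keeps at least a fraction $\tau/m$ of the entropy. As $\rho\le m$, we stop at a pair $\bZ$ of depth less than $L$ with
\[
 \rho\ge\rho_0,\qquad h:=H(\bZ)\ge(\tau/m)^{L}(\varepsilon'/m)\log n.
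\]
The $m$ numbers $\ell(\bZ')-\rho H(\bZ')$ are now at most $\tau h$, and their sum is $\Gamma\ge0$. Therefore $\Gamma\le m\tau h$, and
\[
 \ell(\bF_m)\ge\rho H(\bF_m)-m\tau h\ge(\rho_0^2/m-m\tau)h.
\]

Take $m$ independent copies $(F_i,R_i,\Omega_i,U_i)$ of the objects in Lemma~\ref{lem:array}. Write $\Sigma=\sum_iF_i$, $\mathbf R=(R_1,\dots,R_m)$ and $\mathbf\Omega=(\Omega_2,\dots,\Omega_m)$. Applying~\eqref{eq:children} to $\bF_m$ gives
\begin{equation}\label{eq:lower}
 H(F_1\mid\Sigma,\mathbf R)\ge\ell(\bF_m)/m\ge(\rho_0^2/m^2-\tau)h.
\end{equation}
On the other hand, let $U^*=U_2+\dots+U_m$. Then $\Sigma$ and the values $\pi_{U_i}F_i$ for $i\ge2$ determine $\pi_{U^*}F_1$, so
\[
 H(F_1\mid\Sigma,\mathbf R)\le\sum_{i=2}^m\Bigl(I(F_i;\Omega_i\mid R_i)+H(\pi_{U_i}F_i\mid R_i,\Omega_i)\Bigr)+H(F_1\mid\pi_{U^*}F_1,\mathbf R,\mathbf\Omega).
\]
The sum is $O_m(\tau h)$. The subgroup $U^*$ is determined by data independent of $(F_1,R_1)$, so the last term is at most $\varepsilon_1\log n$ by~\eqref{eq:stable}. For small enough $c_m$ and $\varepsilon_1$, this contradicts~\eqref{eq:lower}.
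\end{proof}

Next we allow some dependence. The passage from a nearly independent pair to independent summands is modelled on~\cite{LM}.

\begin{lemma}\label{lem:dep}
Let $N$ be a power of two and let $\varepsilon>0$. Let $X,Y$ be jointly distributed in $M$, where $X$ takes at most $n$ values. Then there is a subgroup $V$, depending on the value of $Y$, with $|V|\le n^{K(m,N,\varepsilon)}$ and
\[
 H(\pi_VX\mid Y)\le H(X+Y)-H(Y)+I(X;Y)\log N+\frac{H(Y)}N+\varepsilon\log n.
\]
\end{lemma}
\begin{proof}
Let $S_k$ be a sum of $k$ copies of $X$ that are conditionally independent given $Y$, and put $g_k=H(Y+S_k)-H(Y)$. Note that $I(S_k;Y)\le kI(X;Y)$. If $S,S'$ are conditionally independent copies of $S_k$, then submodularity gives
\[
 H(Y+S+S')+H(Y,S,S')\le H(Y+S,S')+H(Y+S',S)\le2H(Y+S)+2H(S).
\]
As $H(Y,S,S')=H(Y)+2H(S\mid Y)$, we get $g_{2k}\le2g_k+2kI(X;Y)$. Hence $g_N/N\le g_1+I(X;Y)\log N$. Also $H(S_N\mid Y)\le H(Y+S_N)=H(Y)+g_N$. Now apply Proposition~\ref{prop:indep} for each value of $Y$, and average.
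\end{proof}

For $A\subseteq M$ and $q\ge2$, let $\|A\|_q=(\E_\chi|\sum_{a\in A}\chi(a)|^q)^{1/q}$, the average being over all characters of $M$. This is non-decreasing in $q$ and lies between $|A|^{1/2}$ and $|A|$. The number of solutions of $a_1+\dots+a_k=a_{k+1}+\dots+a_{2k}$ in $A$ is $\|A\|_{2k}^{2k}$. By H\"older's inequality, $A_1\times\dots\times A_r$ contains at most $\prod_i\|A_i\|_r$ tuples with sum zero.

\begin{proposition}\label{prop:energy}
For all $q\ge2$ and $\varepsilon>0$ there is $K=K(m,q,\varepsilon)$ such that the following holds for large $n$. For every $A\subseteq M$ with $|A|\le n$, some subgroup $V$ with $|V|\le n^K$ satisfies
\[
 \sum_{c\in M/V}|A\cap c|^2\ge n^{-\varepsilon}\|A\|_q^2.
\]
\end{proposition}

The use of exchangeable tuples, the gluing inequality~\eqref{eq:glue} and the final convexity step come from~\cite{LM}. What lets us dispense with tight control of the energies is the repeated halving in the third step.

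\begin{proof}
We may assume that $A$ is non-empty and that $q$ is an even integer. Passing to $A\cup-A$ does not decrease $\|A\|_q$, at most doubles $|A|$, and at most quadruples the left-hand side. So we may also assume that $A=-A$. Put $h=\log n$ and $\kappa(k)=\log\|A\|_{2k}\in[0,h]$. Let $\theta\le1/4$ be a small negative power of two, and put $L=\theta^{-2}$ and $\eta=\theta^{2L+1}$. By pigeonhole, there is a power of two $k\ge\max(q,1/\eta)$, bounded in terms of $q$ and $\theta$, with $\kappa(2k)\le\kappa(k)+\eta h$. Write $\kappa=\kappa(k)$.

\emph{Step 1: sub-tuples keep the energy.}
Let $(X_1,\dots,X_{2k})$ be uniform among the tuples in $A^{2k}$ with sum zero. It is exchangeable and has entropy $2k\kappa$. For a set $B$ of $s\le k$ indices, let $S_B=\sum_{i\in B}X_i$. Two copies of $X_{B^c}$, conditionally independent given $S_B$, yield a zero-sum tuple of length $2(2k-s)$ when one of them is negated. Hence
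\[
 2H(X_{B^c}\mid S_B)+H(S_B)\le2(2k-s)(\kappa+\eta h).
\]
Combining this with $2k\kappa\le H(X_B)+H(X_{B^c}\mid S_B)$ gives
\begin{equation}\label{eq:glue}
 2H(X_B)-H(S_B)\ge2s\kappa-4k\eta h.
\end{equation}

\emph{Step 2: a nearly independent block.}
The function $g(i)=H(X_{i+1}\mid X_1,\dots,X_i)$ is non-increasing, with values in $[0,h]$. The intervals $[\theta s,2s]$ for $s=k\theta^{2l}$, $1\le l\le L$, are disjoint. So one such $s=2^J$ has $g(\theta s)-g(2s)\le\theta^2h$. Note that $\theta s$ is an integer and that $k\eta\le\theta s$.

Choose an integer $u\in[\theta s,(1+2\theta)s]$ maximising $g(u)+\theta hu/s$. Comparison with the right endpoint shows that $u\ge(1+\theta)s$. Comparison with smaller integers gives
\begin{equation}\label{eq:flat}
 g(u)\le g(v)\le g(u)+\theta h(u-v)/s\qquad(u-s\le v\le u).
\end{equation}
For $0\le j\le J$, let $B_j=\{u-2^j+1,\dots,u\}$, and let $P_j=(X_1,\dots,X_{u-2^j})$ be the variables preceding this block. Since $u-s\le2\theta s$, we have $H(X_{B_J})\le2\theta sh+s(g(u)+\theta h)$. So~\eqref{eq:glue} yields
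\begin{equation}\label{eq:start}
 2g(u)-H(S_{B_J}\mid P_J)/s\ge2\kappa-10\theta h.
\end{equation}
By exchangeability and~\eqref{eq:flat}, the two halves of $B_j$ satisfy
\begin{equation}\label{eq:corr}
 I(X_{B_{j-1}};X_{B_j\setminus B_{j-1}}\mid P_j)\le2^{j-1}\cdot2^{j-J}\theta h.
\end{equation}

\emph{Step 3: halving.}
We construct subgroups $0=V_J\le V_{J-1}\le\dots\le V_0$, where $V_j$ is determined by $P_j$. Put $\sigma_j=H(\pi_{V_j}S_{B_j}\mid P_j)$. For each value of $P_j$, apply Lemma~\ref{lem:dep} in $M/V_j$ to
\[
 X=\pi_{V_j}S_{B_{j-1}},\qquad Y=\pi_{V_j}S_{B_j\setminus B_{j-1}},\qquad N=2^{J-j}/\theta,
\]
with $n^s$ and $\theta/s$ in place of $n$ and $\varepsilon$. Let $V_{j-1}$ be the preimage in $M$ of the resulting subgroup. It is determined by $(P_j,Y)$, and hence by $P_{j-1}$.

Given $P_j$, the variables $X$ and $Y$ have the same law, so $H(Y\mid P_j)\ge\sigma_j/2$. Also $H(Y\mid P_j)\le2^{j-1}h$. Averaging over $P_j$ and using~\eqref{eq:corr}, we obtain
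\[
 \frac{\sigma_{j-1}}{2^{j-1}}\le\frac{\sigma_j}{2^j}+2^{j-J}\theta h\Bigl(J-j+\log\frac1\theta+1\Bigr)+\frac{\theta h}{2^{j-1}}.
\]
The errors sum to at most $\theta h(6+2\log(1/\theta))$, whatever the value of $J$. Since $H(X_u\mid P_0)\ge g(u)$, inequality~\eqref{eq:start} gives
\[
 2H(X_u\mid P_0)-H(\pi_{V_0}X_u\mid P_0)\ge2\kappa-\theta h\bigl(16+2\log(1/\theta)\bigr)\ge2\kappa-\varepsilon h
\]
for small enough $\theta$. Fix a value of $P_0$ for which this inequality holds. We obtain an $A$-valued variable $X$ and a subgroup $V=V_0$, which has size $n^{O(1)}$ because $J$ is bounded. With $p_c=\Pr[X\in c]$, Jensen's inequality gives
\[
 2\kappa-\varepsilon h\le H(\pi_VX)+2H(X\mid\pi_VX)\le\sum_cp_c\log\frac{|A\cap c|^2}{p_c}\le\log\sum_c|A\cap c|^2.
\]
As $\kappa\ge\log\|A\|_q$, this completes the proof.
\end{proof}

Proposition~\ref{prop:energy} finds many \emph{elements} in common cosets, whereas we need many \emph{solutions} in one coset. To bridge the gap, we merge the elements of each coset and track a suitable potential. For a non-empty set $\W$ of zero-sum tuples, let $A_i(\W)$ be the set of its $i$-th entries, and define its \emph{excess} by
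\[
 \ex(\W)=|\W|\Big/\prod_{i=1}^r|A_i(\W)|^{1/2}.
\]
The next lemma is proved at the end of the section.

\begin{lemma}\label{lem:increment}
Suppose that $|A_i(\W)|\le n$ for all $i$ and that $\ex(\W)\ge n^\delta$, where $n$ is large in terms of $m,r,\delta$. Then there are a non-empty $\W'\subseteq\W$ and a subgroup $V$ of size $n^{O_{m,r,\delta}(1)}$ with
\[
 |\W'|\ge n^{\delta/(3r)}\ex(\W)\prod_{i=1}^r|\pi_V(A_i(\W'))|^{1/2}.
\]
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
Put $c=\delta/(6r)$. Initially $\ex(\W)\ge n^\delta$. Apply Lemma~\ref{lem:increment}. If some $n^c$ members of $\W'$ have the same image in $(M/V)^r$, stop. Otherwise the image of $\W'$ has excess at least $n^c\ex(\W)$, and we repeat with this image in $M/V$.

The excess never exceeds $n^{r/2}$, so we stop after at most $r/(2c)$ rounds. Lifting back to $M$, we find a subgroup $V$ of size $n^{O(1)}$ and at least $n^c$ of the original tuples in one coset of $V^r$. Adjoining the entries of one of these tuples enlarges $V$ by a factor of at most $m^r$, and puts all of them in $V^r$.
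\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:increment}]
Write $A_i=A_i(\W)$ and $\gamma=\delta/r$. For each $i$, we remove \emph{parts} from $A_i$ until the remainder $A_i^*$ satisfies $\|A_i^*\|_r\le\frac12n^\gamma|A_i|^{1/2}$.

While this fails, Proposition~\ref{prop:energy} with $\varepsilon=\gamma/2$ gives a subgroup $V$ of size $n^{O(1)}$ with $\sum_c|A_i^*\cap c|^2\ge\frac14n^{3\gamma/2}|A_i|$. By dyadic pigeonholing there is $F$ such that the union $B$ of those sets $A_i^*\cap c$ whose size is in $[F,2F)$ satisfies $F|B|\ge n^\gamma|A_i|$. We remove $B$ as a part, noting that
\begin{equation}\label{eq:part}
 |\pi_V(B)|\le|B|/F\le n^{-\gamma}|B|^2/|A_i|.
\end{equation}

At the end, $\prod_iA_i^*$ contains at most $2^{-r}n^\delta\prod_i|A_i|^{1/2}\le|\W|/2$ zero-sum tuples. So, for some $i$, at least $|\W|/(2r)$ members of $\W$ have their $i$-th entry in a part. The parts of $A_i$ are disjoint, so for one of them, say $B$, the set $\W'$ of members with $i$-th entry in $B$ has size at least $|\W||B|/(2r|A_i|)$. With $V$ the subgroup belonging to $B$, inequality~\eqref{eq:part} gives
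\[
 \frac{|\W'|}{|\pi_V(B)|^{1/2}\prod_{j\ne i}|A_j|^{1/2}}\ge\frac{n^{\gamma/2}}{2r}\ex(\W)\ge n^{\gamma/3}\ex(\W).\qedhere
\]
\end{proof}

\section{Matching vector families}\label{sec:mv}

Bhowmick, Dvir and Lovett~\cite{BDL} deduced from the Polynomial Freiman--Ruzsa theorem, then a conjecture, that matching vector families in $\Z_m^d$ have size $2^{o(d)}$. Doron and Goodman~\cite{DG} have recently proved much stronger bounds. We need only the qualitative statement, but for pairings with values in an arbitrary fixed group, so we include a proof. It combines the iterated spectra of Ben-Sasson, Lovett and Ron-Zewi~\cite{BLR} with a spreadness condition of the kind used in~\cite{DG}.

\begin{theorem}\label{thm:mv}
Fix an $m$-torsion group $\Lambda$ and $\eta\in(0,1)$. Let $\beta:X\times Y\to\Lambda$ be bi-additive, where $X,Y$ are $m$-torsion groups, and let $b\in\Lambda$. Suppose that $x_1,\dots,x_t\in X$ and $y_1,\dots,y_t\in Y$ satisfy $\beta(x_i,y_j)=b$ if and only if $i=j$. Then $t=O_{m,\Lambda,\eta}\bigl((|X||Y|)^\eta\bigr)$.
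\end{theorem}

The Balog--Szemer\'edi--Gowers theorem~\cite[Theorem 2.31]{TV} says that a set $S$ with at least $|S|^3/K$ additive quadruples has a subset $S'$ with $|S'|\ge(2K)^{-O(1)}|S|$ and $|S'+S'|\le(2K)^{O(1)}|S'|$. Together with Theorem~\ref{thm:pfr}(i), it gives a subgroup $U$ and an element $y_0$ with
\begin{equation}\label{eq:bsgpfr}
 |U|\le|S|,\qquad|S\cap(y_0+U)|\ge(2K)^{-K_0}|S|,
\end{equation}
where $K_0$ depends only on $m$.

Call a probability measure on $X$ \emph{$\eta$-spread} if every coset of every subgroup $U\le X$ has measure at most $[X:U]^{-\eta}$. A \emph{bi-character} is a map $\psi:X\times Y\to\mathbb C^\times$ that is a character in each variable. Its left and right kernels have the same index, which we call its \emph{size}.

\begin{lemma}\label{lem:bias}
For all $\eta,\xi\in(0,1)$ there is $Q_0(m,\eta,\xi)$ such that the following holds. If $\psi$ has size $Q>Q_0$, the measures $\mu,\nu$ are $\eta$-spread, and $|f|,|g|\le1$, then $|\E_{x\sim\mu,y\sim\nu}f(x)g(y)\psi(x,y)|\le\xi$.
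\end{lemma}
\begin{proof}
Put $\widehat\mu(y)=\E_{x\sim\mu}\psi(x,y)$. By Cauchy--Schwarz, it suffices to show that $\E_{y,y'\sim\nu}|\widehat\mu(y-y')|\le\xi^2$. Spreadness passes to quotients, so we may assume that both kernels are trivial and $|X|=|Y|=Q$.

Let $\delta_0=\xi^2/2$, $\delta_{i+1}=\delta_i^2/2$ and $S_i=\{y\mid|\widehat\mu(y)|\ge\delta_i\}$. With $L=\lceil2K_0/\eta^2\rceil$, some $i<L$ has $|S_{i+1}|\le Q^{1/L}|S_i|$. Choose phases $\epsilon_y$ with $\epsilon_y\widehat\mu(y)=|\widehat\mu(y)|$. Then
\[
 \delta_i^2|S_i|^2\le\E_{x\sim\mu}\Bigl|\sum_{y\in S_i}\epsilon_y\psi(x,y)\Bigr|^2\le\sum_{y,y'\in S_i}|\widehat\mu(y-y')|.
\]
So at least $\delta_{i+1}|S_i|^2$ pairs from $S_i$ have their difference in $S_{i+1}$. Hence $S_i$ has at least $|S_i|^3/K$ additive quadruples, where $K=\delta_{i+1}^{-2}Q^{1/L}$. Take $U$ and $y_0$ from~\eqref{eq:bsgpfr}. The annihilator $U^\perp\le X$ has index $|U|$, so Parseval's identity and spreadness give
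\[
 \delta_i^2(2K)^{-K_0}|S_i|\le\sum_{y\in y_0+U}|\widehat\mu(y)|^2\le|U|\sum_{c\in X/U^\perp}\mu(c)^2\le|U|^{1-\eta}\le|S_i|^{1-\eta}.
\]
Therefore $|S_0|\le|S_i|=O_{m,\eta,\xi}(Q^{\eta/2})$. Every point has $\nu$-measure at most $Q^{-\eta}$, so $\E|\widehat\mu(y-y')|\le\delta_0+|S_0|Q^{-\eta}\le\xi^2$ for large $Q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mv}]
The $x_i$ are distinct, as are the $y_i$. For non-empty $E\subseteq[t]$, let $X_E$ be generated by the differences $x_i-x_{i'}$ with $i,i'\in E$, and define $Y_E$ likewise. Choose $E$ maximising $|E|/(|X_E||Y_E|)^\eta$. Then $t\le|E|(|X||Y|)^\eta$, so it is enough to show that $|E|$ is bounded. Fix $e\in E$. By maximality, for uniform $i\in E$ the laws of $x_i-x_e$ and $y_i-y_e$ are $\eta$-spread on $X_E$ and $Y_E$.

For each character $\chi$ of $\Lambda$, let $\psi_\chi=\chi\circ\beta$ on $X_E\times Y_E$, and let $Q_\chi$ be its size. For $i,j\in E$ we can write
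\begin{equation}\label{eq:factor}
 \chi(\beta(x_i,y_j)-b)=f_\chi(i)\,g_\chi(j)\,\psi_\chi(x_i-x_e,y_j-y_e),
\end{equation}
where $f_\chi$ and $g_\chi$ take values in the $m$-th roots of unity. Define
\[
 R_0=1,\qquad L_l=(mR_l)^{2|\Lambda|},\qquad R_{l+1}=R_l+Q_0\bigl(m,\eta,1/(2|\Lambda|L_l^2)\bigr).
\]
For some $l\le|\Lambda|$, no $Q_\chi$ lies in $(R_l,R_{l+1}]$. Classify each $i\in E$ by recording, for every $\chi$ with $Q_\chi\le R_l$, the values $f_\chi(i)$ and $g_\chi(i)$ and the classes of $x_i-x_e$ and $y_i-y_e$ modulo the kernels of $\psi_\chi$. The largest class $E'$ has size at least $|E|/L_l$.

If $Q_\chi\le R_l$, then~\eqref{eq:factor} is constant on $E'\times E'$, and the constant is $1$, as the diagonal shows. This case includes the trivial character. For the other $\chi$, Lemma~\ref{lem:bias}, with the indicator of $E'$ absorbed into $f$ and $g$, shows that the average of~\eqref{eq:factor} over $E'\times E'$ has modulus at most $1/(2|\Lambda|)$. Summing over $\chi$,
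\[
 \frac1{|E'|}=\Pr_{i,j\in E'}[\beta(x_i,y_j)=b]\ge\frac1{2|\Lambda|}.
\]
Thus $|E|\le2|\Lambda|L_l$, which is bounded.
\end{proof}

\section{Sparsification algorithm}\label{sec:alg}

In this section we prove Theorem~\ref{thm:alg}. Fix $G$ and $\theta_1,\dots,\theta_r$ witnessing that $P$ embeds in an equation. Let $G$ be $m$-torsion, and let $P'\subseteq G^r$ be the image of $P$ under $(\theta_1,\dots,\theta_r)$. As in~\cite{BG,BNOZ}, we work in the quotient defined by the linear relaxation of the instance.

Given an instance $(X,C)$, take the free $\Z_m$-module with basis $e_{x,i}$ for $x\in X$ and $i\in[r]$. A clause $c=(x_1,\dots,x_r)$ gives the relation $e_{x_1,1}+\dots+e_{x_r,r}$. Greedily choose a set $C_0$ of clauses whose relations generate the same subgroup as all the relations. Each choice at least doubles the subgroup, so $|C_0|\le rn\log m$. Let $M$ be the quotient by this subgroup, and put
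\[
 w_c=(e_{x_1,1},\dots,e_{x_r,r})\in M^r .
\]
Every $w_c$ has sum zero. An assignment $\sigma$ that satisfies $C_0$ induces a homomorphism $\varphi_\sigma:M\to G$ with $\varphi_\sigma(e_{x,i})=\theta_i(\sigma(x))$. Since the $\theta_i$ are injective, $\sigma$ satisfies $c$ if and only if $\varphi_\sigma(w_c)\in P'$.

Let $K$ be the constant from Theorem~\ref{thm:structure}.

\begin{definition}
A subgroup of $M$ is \emph{small} if it is generated by at most $K\log n$ of the elements $e_{x,i}$. A clause $c\notin C_0$ is \emph{removable} if there is a small subgroup $V$ with $w_c\in V^r$ such that the following holds. Whenever $\varphi\in\Hom(V,G)$ satisfies $\varphi(w_{c'})\in P'$ for all other clauses $c'$ with $w_{c'}\in V^r$, it also satisfies $\varphi(w_c)\in P'$.
\end{definition}

\begin{lemma}\label{lem:count}
If $n$ is large and no clause is removable, then $|C\setminus C_0|<n^{r/2+\delta}$.
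\end{lemma}
\begin{proof}
The tuples $w_c$ with $c\notin C_0$ are distinct, since a repetition would make a clause removable. If there are at least $n^{r/2+\delta}$ of them, then Theorem~\ref{thm:structure} gives $n^{\delta/(6r)}$ of them whose entries generate a subgroup $V$ of size at most $n^K$. At most $\log|V|$ of these entries already generate $V$, so $V$ is small.

None of these clauses is removable. So for each such $c$ there is $\varphi_c\in\Hom(V,G)$ with $\varphi_c(w_c)\notin P'$ and $\varphi_c(w_{c'})\in P'$ for all the others. Keep only those for which $\varphi_c(w_c)$ takes its most frequent value $b$. At least $n^{\delta/(6r)}/|G|^r$ clauses remain, and among them $\varphi_c(w_{c'})=b$ if and only if $c=c'$.

Apply Theorem~\ref{thm:mv} to the evaluation map $V^r\times\Hom(V,G)\to G^r$. We have $|V^r|\,|\Hom(V,G)|\le n^{K(r+\log|G|)}$, so a small enough $\eta$ gives a contradiction.
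\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:alg}]
Compute $C_0$ and $M$, and then delete removable clauses one at a time while any exist. An assignment $\sigma$ satisfying the remaining clauses satisfies $C_0$, so restricting $\varphi_\sigma$ to the relevant small subgroup shows that it satisfies the deleted clause too. Thus the satisfying assignments never change. By Lemma~\ref{lem:count}, $O(n^{r/2+\delta})$ clauses remain at the end.

Computations in $M$ take polynomial time, by linear algebra over $\Z_m$. There are $n^{O(\log n)}$ small subgroups, and each has polynomially many elements and polynomially many homomorphisms to $G$. So removability can be tested exhaustively in time $n^{O(\log n)}$.

Finally, no clause can be deleted from a non-redundant instance. Hence $\NRD(P,n)=O(n^{r/2+\delta})$ for every $\delta>0$.
\end{proof}

\section{Lower bounds}\label{sec:lower}

The predicate $\LIN^*_{r,G}$ embeds in an equation, so Theorem~\ref{thm:alg} gives the upper bound in Theorem~\ref{thm:main}. The lower bound is the natural extension to arity $r$ of the ternary bound in~\cite{BG}.

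\begin{proposition}\label{prop:lower}
For $r\ge3$ and $|G|\ge3$, we have $\NRD(\LIN^*_{r,G},rN^2)\ge N^r$ for every $N\ge1$.
\end{proposition}
\begin{proof}
Take disjoint sets $U_1,\dots,U_r$ of size $N$, with indices read modulo $r$. Introduce a variable $x_{uv}$ for all $u\in U_i$ and $v\in U_{i+1}$. For every $(u_1,\dots,u_r)\in\prod_iU_i$, introduce the clause $(x_{u_1u_2},x_{u_2u_3},\dots,x_{u_ru_1})$.

Any map $a:\bigcup_iU_i\to G$ gives an assignment $x_{uv}\mapsto a(u)-a(v)$. This assignment violates the clause of $(u_1,\dots,u_r)$ exactly when $a(u_1)=\dots=a(u_r)$. Fix distinct non-zero $g,g'\in G$. To violate only the clause of $(u_1^*,\dots,u_r^*)$, let $a$ be $0$ on the $u_i^*$, let it be $g$ on the rest of $U_1$, and let it be $g'$ elsewhere. Then $a(u_1)=a(u_2)$ forces this common value to be $0$, so no other clause is violated.
\end{proof}

Taking $N=\lfloor\sqrt{n/r}\rfloor$ completes the proof of Theorem~\ref{thm:main}.

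\begin{remark}\label{rem:sharp}
The same configuration shows that the exponent $r/2$ in Theorem~\ref{thm:structure} is optimal. In the free $\Z_m$-module on $\bigcup_iU_i$, let $A_i=\{e_u-e_v\mid u\in U_i,\ v\in U_{i+1}\}$. These sets have size $n=N^2$ and support $n^{r/2}$ zero-sum tuples. Fix a subgroup $V$, and consider the graph of pairs $uv$ with $e_u-e_v\in V$. A forest with $f$ edges in this graph generates a subgroup of order $m^f$, so the graph has at most $2\log|V|$ non-isolated vertices. Hence $V^r$ contains at most $(2\log|V|)^r$ of the tuples.
\end{remark}

\end{document}
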